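\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\oL}{\mathscr L}
\newcommand{\oA}{\mathscr A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bB}{\mathbf B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Bs}{B_{\mathbf s}}
\newcommand{\nB}{\nabla_{\!B}}
\newcommand{\one}{\mathbf 1}
\newcommand{\wrt}{\,\mathrm d}
\newcommand{\var}{\operatorname{var}}
\newcommand{\sk}[2]{\langle #1,#2\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
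\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Endpoint variational inequalities]{Endpoint variational inequalities and analyticity for nonsymmetric Ornstein-Uhlenbeck semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the $\varrho$-variation of the orbits of a nonsymmetric, possibly infinite dimensional, Ornstein-Uhlenbeck semigroup with invariant measure $\gamma_\infty$. If the semigroup is analytic on $L^2(\gamma_\infty)$, then for every $\varrho>2$ the variation is of weak type $(1,1)$, with a constant depending only on $\varrho$ and on the angle of analyticity. Conversely, if such an inequality holds uniformly for the tensor powers of the semigroup, then the semigroup is analytic. As a consequence, the variation of the heat semigroup on $\R^n$ is of weak type $(1,1)$ with a constant independent of $n$.
\end{abstract}

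\maketitle

\section{Introduction}
For $\varrho\geq1$ and a function $\varphi$ on $(0,\infty)$ put
\[
\var_\varrho\varphi=\sup_{t_0<\dots<t_k}\Big(\sum_{i=1}^k|\varphi(t_i)-\varphi(t_{i-1})|^\varrho\Big)^{1/\varrho}.
\]
The \emph{variation operator} of a semigroup $(T(t))_{t>0}$ acting on functions is
\[
\cV_\varrho f(x)=\sup_{t>0}|T(t)f(x)|+\var_\varrho\big(T(\cdot)f(x)\big).
\]
If the functions $T(t)f$ are only defined almost everywhere, we take the lattice supremum over finite sets of times. A bound for $\cV_\varrho$ contains the maximal inequality, and it also limits the number of fluctuations of any given size in almost every orbit.

On $L^r$, $1<r<\infty$, there is a general theory. It starts from the maximal theorem of E.~M.~Stein \cite{St}. For $\varrho>2$ the operator $\cV_\varrho$ is bounded for symmetric Markovian semigroups (R.~Jones and K.~Reinhold \cite{JR}) and for analytic semigroups of positive contractions (C.~Le Merdy and Q.~Xu \cite{LMX}). The latter result rests on the $H^\infty$-calculus. For analytic Ornstein-Uhlenbeck semigroups, A.~Carbonaro and O.~Dragi\v cevi\'c \cite{CD} determined the optimal angle of this calculus. Their estimates hold in infinite dimension and involve a single parameter of the semigroup, the sectoriality angle $\vartheta_2^*$ of the generator on $L^2(\gamma_\infty)$.

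The general theory does not reach $L^1$. By an example of D.~Ornstein \cite{Or}, symmetry and the Markov property do not even ensure almost everywhere convergence there. In the Gaussian setting the endpoint has been treated through kernel estimates on $\R^n$. P.~Sj\"ogren \cite{Sj} proved the weak type $(1,1)$ of the classical maximal operator. V.~Casarino, P.~Ciatti and P.~Sj\"ogren proved it for the maximal operator \cite{CCS1} and for $\cV_\varrho$, $\varrho>2$, \cite{CCS2} of every nondegenerate Ornstein-Uhlenbeck semigroup; see also \cite{CCS3}. Their constants depend on the dimension and on the coefficients, and the infinite dimensional case is raised as a problem in \cite{CCS1}. For the classical semigroup, the infinite dimensional maximal inequality is equivalent to a dimension-free bound for the heat maximal operator \cite{Leb}, whose weak type constant was shown to be $O(\log n)$ by D.~Spector and C.~Stockdale \cite{SS}. We know of no earlier dimension-free endpoint bound for the variation, even in the classical case.

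\subsection*{Main result}
Let $(T(t))_{t>0}$ be an analytic Ornstein-Uhlenbeck semigroup on a separable Banach space. In Theorems~\ref{t:finite} and~\ref{t:infinite} we show that, for every $\varrho>2$,
\begin{equation}\label{eq:main}
\gamma_\infty\{\cV_\varrho f>\alpha\}\leq\frac{C(\varrho,\vartheta_2^*)}{\alpha}\,\|f\|_{L^1(\gamma_\infty)},\qquad\alpha>0.
\end{equation}
Thus the parameter that governs the functional calculus governs the endpoint as well. Both hypotheses are needed. The inequality fails for $\varrho=2$ already in finite dimension \cite{CCS2}. Moreover, Theorem~\ref{t:infinite} shows that an Ornstein-Uhlenbeck semigroup is analytic \emph{if and only if} its tensor powers satisfy \eqref{eq:main} with a common constant. We do not obtain the limiting jump inequality at $\varrho=2$, and we have not optimised the constant.

\subsection*{Outline of the proofs}
We index the times by the leaves of a dyadic tree and run a Gaussian Markov chain from the root to the leaves. If all branches use the same noise, the chain ends at one point $x$ and the leaves display the orbit of $x$. If different subtrees use independent noises, then orthogonality becomes available. The proof compares these two models in three steps.

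The first step is a covering theorem (Theorem~\ref{t:cover}) for superlevel sets of semiconvex functions, such as $\log T(t)f$. This is where the Gaussian structure excludes examples like Ornstein's. The idea of perturbing a F\"ollmer drift and exploiting semiconvexity is due to R.~Eldan and J.~Lee \cite{EL} and J.~Lehec \cite{Le}. We perturb in two consecutive phases of opposite sign, along a size-biased branch in the sense of \cite{LPP}.

The second step (Proposition~\ref{p:cross}) bounds the number of level crossings in the independent model by a Dirichlet energy. It uses the first-hit second moment argument of I.~Benjamini, R.~Pemantle and Y.~Peres \cite{BPP}, and hypercontractivity.

The third step (Section~\ref{s:proof}) transfers the \emph{number} of crossings to the orbits. A maximal inequality would not suffice for this, since the crossings of an orbit occur at nested scales. We pay for them with tokens that travel down the tree.

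\section{Notation}
Fix $N\geq1$. The dyadic subintervals of $o=(0,1]$ of length at least $2^{-N}$ form a binary tree with root $o$. A vertex $v$ has length $|v|$, parent $v^-$, and left and right children $v_0,v_1$. Leaves are denoted by $\ell$. We say that $u$ is at \emph{depth} $d$ in $v$ if $u\subseteq v$ and $|u|=2^{-d}|v|$. A \emph{path} is a descending chain of consecutive vertices, and a \emph{branch} is a path from the root to a leaf.

In the \emph{branching model} the vertices $v\neq o$ carry independent centred Gaussian vectors $W_v\in\R^n$ of covariance $|v|I$. Let $\cF_v$ be generated by the $W_u$ with $u\supseteq v$, and by the starting point if there is one. A family $(y_v)$ is \emph{adapted} if each $y_v$ is a Borel function of these variables. We write $\bar y_v=\E[y_v|\cF_{v^-}]$, meaning the everywhere defined Gaussian integral in $W_v$. In the \emph{common model} all vertices of the same length carry the same vector. Each branch has the same law in the two models, so
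\begin{equation}\label{eq:same}
\E\sum_vy_v\ \text{ is the same in both models, for every adapted }(y_v).
\end{equation}
Unless otherwise stated, we work in the branching model. Constants $C$ are absolute in Sections~\ref{s:cover} and~\ref{s:spine}. Elsewhere they may depend on $\vartheta_2^*$ and on the exponents, but on nothing else.

\section{Finite dimensional nondegenerate Ornstein-Uhlenbeck operators}
After a linear change of variables, the invariant measure is the standard Gaussian measure $\gamma$ on $\R^n$, and the negative generator is $\oL=\nabla^*B\nabla$, with the adjoint taken in $L^2(\gamma)$ \cite[Section~3]{CD}. Here $B$ is a real matrix whose symmetric part $\Bs$ is positive definite. The smallest closed sector containing the numerical range of $B$ has half-angle $\vartheta_2^*<\pi/2$, and $\widetilde B=\Bs^{-1/2}B\Bs^{-1/2}$ has norm $1/\cos\vartheta_2^*$. The semigroup is
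\[
T(t)f(x)=\int f\big(e^{-tB^*}x+Q_t^{1/2}y\big)\wrt\gamma(y),\qquad Q_t=I-e^{-tB^*}e^{-tB}.
\]
We also need the symmetric objects
\[
\oA=\nabla^*\Bs\nabla,\qquad P_t=e^{-t\oA},\qquad\nB=\Bs^{1/2}\nabla,\qquad\cE(f)=\|\nB f\|_2^2 .
\]

\begin{lemma}\label{l:mehler}
Let $1<q<\infty$ and $t>0$.
\begin{itemize}
\item[(i)] We have
\begin{align*}
\|\nB T(t)f\|_q&\leq C\min\{\|\nB f\|_q,\ t^{-1/2}\|f\|_q\},\\
\|\oL T(t)f\|_q&\leq C\min\{t^{-1/2}\|\nB f\|_q,\ t^{-1}\|f\|_q\},
\end{align*}
and likewise for $P_t$ and $\oA$.
\item[(ii)] If $f>0$ is bounded and $F=\log T(t)f$, then
\[
F(x+\Bs^{1/2}\xi)\geq F(x)+\sk{\nB F(x)}{\xi}-C|\xi|^2/t.
\]
\item[(iii)] Pointwise, $|\nB P_tf|\leq P_t|\nB f|$ and $P_t(|f-P_tf(x)|^q)(x)\leq Ct^{q/2}P_t(|\nB f|^q)(x)$. If $t\geq2s$, then $P_s((P_tf)^4)\leq(P_{s+t}(f^2))^2$ for real $f$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $z$ range over the sector of half-angle $3\pi/4-\vartheta_2^*/2$. Then $|\Bs^{1/2}h|^2\leq C|\sk{(z+B)h}{h}|$, so $\|\Bs^{1/2}(z+B)^{-1}\Bs^{1/2}\|\leq C$. Hence
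\[
z\Bs^{1/2}(z+B)^{-1}\Bs^{-1/2}=I-\Bs^{1/2}(z+B)^{-1}\Bs^{1/2}\widetilde B
\]
is bounded, and a contour integral gives $\|\Bs^{1/2}e^{-tB}\Bs^{-1/2}\|\leq C$. Since $\sk{Q_th}{h}=2\int_0^t|\Bs^{1/2}e^{-rB}h|^2\wrt r$, it follows that
\begin{equation}\label{eq:matrix}
\|\Bs^{1/2}e^{-tB}Q_t^{-1/2}\|\leq Ct^{-1/2}.
\end{equation}
The gradient bounds in (i) now follow from
\[
\nabla T(t)f(x)=e^{-tB}T(t)\nabla f(x)=e^{-tB}Q_t^{-1/2}\int y\,f\big(e^{-tB^*}x+Q_t^{1/2}y\big)\wrt\gamma(y).
\]
They apply to $B^*$ and $\Bs$ too, and duality gives the bounds for $\oL T(t)$. The function $F(x)+\frac12|Q_t^{-1/2}e^{-tB^*}x|^2$ is the logarithm of a Laplace transform, hence convex, so \eqref{eq:matrix} gives (ii).

The first claim in (iii) follows from $\nabla P_t=e^{-t\Bs}P_t\nabla$. The second is the Maurey-Pisier inequality \cite{Pi} for the covariance $I-e^{-2t\Bs}\leq2t\Bs$. For the third, start the process of $P$ at a point. In an eigendirection of $\Bs$ with eigenvalue $\lambda$, the squared correlation of its positions at times $s$ and $s+t$ is $(e^{2s\lambda}-1)/(e^{2(s+t)\lambda}-1)\leq1/3$. So Nelson's $L^2$--$L^4$ inequality \cite{Ne} applies.
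\end{proof}

\subsection*{Main theorem in the finite dimensional case}
\begin{theorem}\label{t:finite}
For every $\varrho>2$ there is $C=C(\varrho,\vartheta_2^*)$ such that $\gamma\{\cV_\varrho f>\alpha\}\leq C\|f\|_1/\alpha$ for all $f\in L^1(\gamma)$ and $\alpha>0$.
\end{theorem}
The proof is completed in Section~\ref{s:proof}. We record some reductions here. It is enough to treat finite sets of times, and so by density and linearity we may assume $f\in C_b^\infty$ and $f>0$. Replacing $B$ with a multiple, we may assume that all times lie in $(0,1]$. Set
\[
g(t,x)=1-e^{-T(t)f(x)}\in(0,1).
\]
Then $\partial_tg+\oL g=e^{-T(t)f}|\nB T(t)f|^2\geq|\nB g|^2$. Since $\int g(t)\wrt\gamma\leq\|f\|_1$, we get
\begin{equation}\label{eq:super}
\int_0^\infty\cE(g(t))\wrt t\leq\|f\|_1,\qquad g(t')\geq T(t'-t)g(t)\quad(t'\geq t).
\end{equation}
We shall prove that, with the variation taken over $(0,1]$,
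\begin{equation}\label{eq:strong}
\int\big(\var_\varrho g(\cdot,x)\big)^\varrho\wrt\gamma(x)\leq C\|f\|_1 .
\end{equation}
This implies the theorem. Indeed, outside a set of measure $C\|f\|_1$ both $\var_\varrho g$ and $g(1,\cdot)$ are at most $1/4$. There $g\leq1/2$, whence $\cV_\varrho f\leq2$, and the general case follows by homogeneity.

\section{A covering theorem for branching Gaussian vectors}\label{s:cover}
Suppose a Borel set $H_\ell\subseteq(\R^n)^N$ is given for each leaf. We say that $\ell$ is \emph{hit} if the vector of the $W_u$ along its branch belongs to $H_\ell$. Put $p_\ell=\beta_\ell=\one_{\{\ell\text{ is hit}\}}$ and
\[
p_v=\bar p_{v_0}+\bar p_{v_1}-\bar p_{v_0}\bar p_{v_1},\qquad\beta_v=\min\{1,\bar\beta_{v_0}+\bar\beta_{v_1}\}.
\]
Thus $p_v$ is the conditional probability, given $\cF_v$, that $v$ contains a hit leaf. A \emph{cover} is an adapted set of vertices which, for all values of the $W_u$, meets the branch of every hit leaf. By induction, $\beta_o$ is the least expected cardinality of a cover. It is attained by the maximal vertices with $\beta_v=1$.

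\begin{theorem}\label{t:cover}
There are absolute constants $R$ and $C$ with the following property. Let $\Psi_\ell$ be continuous functions on $(\R^n)^N$ such that for every $\ell$ and $w$ there is $\nu$ with
\begin{equation}\label{eq:semi}
\Psi_\ell(w+\xi)\geq\Psi_\ell(w)+\sk\nu\xi-\tfrac12\Big(\sum_k|\xi_k|\Big)^2\qquad\text{for all }\xi .
\end{equation}
Then $\beta_o(\{\Psi_\ell>R\})\leq C\,p_o(\{\Psi_\ell>0\})$.
\end{theorem}

We derive it from the next proposition, whose proof is given in Section~\ref{s:spine}.

\begin{proposition}\label{p:cover}
Let $\mathbf e\in\R^n$ be a unit vector. Suppose that for every $\ell$, $w\in H_\ell$ and $\xi$ there is a sign $\pm$ such that
\begin{equation}\label{eq:H}
w+z\xi+(b_k\mathbf e)_k\in H_\ell\quad\text{whenever}\quad\pm z\geq0\ \text{ and }\ \sum_kb_k\geq\tfrac12z^2\Big(\sum_k|\xi_k|\Big)^2 .
\end{equation}
Then $\beta_o\leq Cp_o$.
\end{proposition}

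\begin{proof}[Proof of Theorem~\ref{t:cover}]
Write $\beta$ and $p$ for the two quantities to be compared. Add a coordinate direction $\mathbf e$ to $\R^n$, and let $S_\ell$ be the sum of $\sk{W_u}{\mathbf e}$ along the branch of $\ell$. The sets $\widetilde H_\ell=\{\Psi_\ell+S_\ell>R/2\}$ satisfy \eqref{eq:H}. Since $\E\max_\ell|S_\ell|\leq\sum_k2^{-k/2}\sqrt{2\log2^{k+1}}$, we have $p_o(\widetilde H)\leq p+C/R$. Take a cover for $\widetilde H$, and let the new coordinate follow the common model. With probability $1/2$ all $S_\ell$ are nonnegative, and freezing the new coordinate then gives a cover for $\{\Psi_\ell>R\}$. Therefore
\begin{equation}\label{eq:floor}
\beta\leq C_1(p+1/R).
\end{equation}

We remove the additive term by tensorisation. Assume $\beta>0$, take $k=\lceil1/(2\beta)\rceil$ independent copies of the model, and let $\Psi'_\ell$ be the maximum of the $k$ copies of $\Psi_\ell$. It satisfies \eqref{eq:semi}, and $p'\leq kp$ in the obvious notation. We claim that $\beta'\geq1/8$. Given the claim, \eqref{eq:floor} for $\Psi'$ with $R=16C_1$ gives $kp\geq1/(16C_1)$, and hence $\beta\leq24C_1p$.

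In a single copy, define $y_o=\beta$ and $y_u=y_v\beta_u/(\bar\beta_{v_0}+\bar\beta_{v_1})$ for the children $u$ of $v$, with $0/0=0$. Then $y_v\leq\beta_v\leq1$, $\bar y_{v_0}+\bar y_{v_1}=y_v$, and $y_\ell$ vanishes unless $\ell$ is hit. Let $\mathcal S$ be the optimal cover for $\Psi'$. For the $j$th copy, $\E\sum_{v\in\mathcal S}y_v^j=\beta$. Along any fixed branch, $\sum_{i\neq j}y^i$ is a nonnegative supermartingale independent of the $j$th copy, with initial value $(k-1)\beta\leq1/2$. It exceeds $1$ with probability at most $1/2$. Splitting the mass of $y^j$ among the leaves, we obtain
\[
\E\sum_{v\in\mathcal S}y_v^j\,\one_{\{\sum_iy^i_v\leq2\}}\geq\beta/2 .
\]
Summing over $j$ gives $2\beta'\geq k\beta/2\geq1/4$.
\end{proof}

\section{Proof of Proposition~\ref{p:cover}}\label{s:spine}
We allow arbitrary variances $\tau_1,\dots,\tau_N$ of sum at most $1$ in place of $2^{-1},\dots,2^{-N}$. Then a subtree, with the vectors above it frozen, is a model of the same kind.

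Let $\eta=e^{-D_0}$, where $D_0$ is a large absolute constant. Call $v$ \emph{high} if $p_v\geq\eta$. Put $M_v=p_v$ if $v$ is high or a leaf, and $M_v=\bar M_{v_0}+\bar M_{v_1}$ otherwise. Then $p_v\leq M_v$. The maximal high vertices form a cover, so $\eta\beta_o\leq M_o$. It therefore suffices to prove $M_o\leq2p_o$.

By induction on $N$ we may assume $M_v\leq2p_v$ for $v\neq o$. We may also assume that $o$ is neither high nor a leaf, and that $M_o>0$. Then $M_v\leq4\eta$ whenever $v$ is not high, and
\begin{equation}\label{eq:overlap}
M_o-p_o=\E{\sum_v}'\bar p_{v_0}\bar p_{v_1}\leq\E{\sum_v}'\bar M_{v_0}\bar M_{v_1}.
\end{equation}
The sum runs over the inner vertices that are not contained in a high vertex.

\subsection*{The spine}
Realise the vectors along a branch as increments of a Brownian motion $\bB$ over consecutive time intervals of lengths $\tau_k$, called \emph{edges}. At a time $s$ on the edge ending at $v$, let $h_s$ and $p_s$ be the conditional expectations of $M_v$ and $p_v$. They are Gaussian integrals defined for every path, and $p_s\leq h_s\leq2p_s\leq2$.

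Let $\Q$ be the law of a random branch and path, the \emph{spine}, stopped at its first high vertex. It is defined by giving the density $h_s/M_o$, with respect to Wiener measure, to the event of being on a given edge at time $s$. By Girsanov's theorem,
\[
\wrt\bB=\theta\wrt s+\wrt\widetilde\bB,\qquad\theta=\nabla\log h,
\]
where $\widetilde\bB$ is a $\Q$-Brownian motion. At a vertex $v$ which is not high, the child $u$ is chosen with probability $\pi_u=\bar M_u/M_v$, and $h$ is multiplied by $\pi_u$. Along the edges, $\log h$ has the same increments as
\[
\Lambda_s=\int_0^s\theta\cdot\wrt\widetilde\bB+\frac12\int_0^s|\theta|^2 .
\]
For $j\geq0$ let $\sigma_j$ be the first time at which $\Lambda=j$, and let $h_{(j)}=h_{\sigma_j}$, with $h_{(0)}=M_o$. If the spine ends first, we set $\sigma_j=\infty$ and $h_{(j)}=0$. Note that
\begin{equation}\label{eq:ladder}
h_s\leq e^ih_{(j)}\qquad(\sigma_j\leq s\leq\sigma_{j+i}).
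\end{equation}
Define $\cU(D)=\E_\Q\#\{j:h_{(j)}\geq e^{-D}\}$.

\begin{lemma}\label{l:occ}
If $D_0$ is large enough, then $\cU(D)\leq C\eta^{-1/20}\exp(D^{1/5})$ for all $D\geq0$, with $C$ independent of $D_0$.
\end{lemma}

The lemma finishes the proof of the proposition, as follows. The right-hand side of \eqref{eq:overlap} equals $M_o\E_\Q\sum M_v\pi_{v_0}\pi_{v_1}$, summed over the vertices at which the spine chooses a child. For such a vertex between $\sigma_j$ and $\sigma_{j+1}$ we have $M_v\leq(4\eta)^{1/2}(e\,h_{(j)}\Pi)^{1/2}$, where $\Pi$ is the product of the probabilities $\pi$ used since $\sigma_j$. At $v$ the conditional mean of $\Pi^{1/2}$ drops by $\Pi^{1/2}(1-\pi_{v_0}^{3/2}-\pi_{v_1}^{3/2})\geq\Pi^{1/2}\pi_{v_0}\pi_{v_1}$. Telescoping, we get
\[
M_o-p_o\leq C\eta^{1/2}M_o\,\E_\Q\sum_jh_{(j)}^{1/2}\leq C\eta^{1/2}M_o\sum_{D=0}^\infty e^{-D/2}\cU(D)\leq C\eta^{9/20}M_o .
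\]
For large $D_0$ this is at most $M_o/2$, as required.

\subsection*{Proof of Lemma~\ref{l:occ}}
On a single edge, successive values $h_{(j)}$ have ratio $e$. Hence $\cU(D)\leq1+N(D+2)$. An edge on which $h$ reaches $4\eta$ is the last one with conditional probability at least $1/2$. Hence $\cU(D)\leq2D_0+3$ for $D\leq D_0-2$.

Now let $D\geq D_0-2$ and $m=\lceil D^4\rceil$. On $\{\sigma_j<\infty\}$ consider the events
\begin{gather*}
A_j=\{h_{(j+m)}\geq e^{-D}\},\qquad E_j=\{\sigma_{j+3m}=\infty\},\qquad L_j=\{\sigma_j+1/m\leq\sigma_{j+2m}<\infty\},\\
F_j=\{h_{(i)}\geq e^{-0.99D}\text{ for some }j\leq i\leq j+3m\}.
\end{gather*}
We shall show that, conditionally on the past at time $\sigma_j$,
\begin{equation}\label{eq:window}
\Q(A_j)\leq C\big(\eta^{-1/20}\Q(E_j)+\Q(F_j)+\Q(L_j)+e^{-D/12}\big).
\end{equation}
At most $3m$ of the $E_j$ occur, and at most $2m^2$ of the $L_j$, since the total time is at most $1$. By \eqref{eq:ladder}, $A_j$ forces $h_{(j)}\geq e^{-D-m}$. Summing \eqref{eq:window} over such $j$ gives
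\[
\cU(D)\leq Cm^2\eta^{-1/20}+Cm\,\cU(0.99D)+Ce^{-D/12}\,\cU(D+m).
\]
Let $K=\sup_D\cU(D)\exp(-D^{1/5})$, which is finite. For large $D$, both $Cm\exp((0.99D)^{1/5}-D^{1/5})$ and $C\exp((D+m)^{1/5}-D/12)$ are below $1/4$. So $K\leq C\eta^{-1/20}+K/2$, which proves the lemma. It remains to prove \eqref{eq:window}.

\smallskip\noindent\emph{Two perturbations.}
All integrals below start at $\sigma_j$. Let $\zeta$ be the first time at which $\sigma_{j+2m}$ is reached, or the spine ends, or time $1/m$ has elapsed, or $\int|\theta|^2=6m$. Let $\chi_s=1$ up to $\sigma_{j+m}$, and $\chi_s=-(1-1/D)$ afterwards. For
\[
z=z_+=\frac{D}{100m}\qquad\text{or}\qquad z=z_-=-\frac1{\sqrt m}
\]
define, up to time $\zeta$,
\[
a=z\chi\theta+3z^2m\,\mathbf e,\qquad\widehat\bB=\bB+\int a,\qquad Y=\int a\cdot\wrt\widetilde\bB+\int a\cdot\theta+\frac12\int|a|^2 .
\]
A hat denotes a quantity evaluated on $\widehat\bB$, along the same branch. Let $\xi_k$ be the integral of $\chi\theta$ up to $\zeta$ over the $k$th edge. Then $(\sum|\xi_k|)^2\leq6m(\zeta-\sigma_j)$. Continue the three paths after $\zeta$ with the same future noise. By \eqref{eq:H}, a leaf hit by the original path is hit by at least one of the two perturbed paths. Consequently
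\begin{equation}\label{eq:dich}
\hat p_\zeta\geq p_\zeta/2\quad\text{for at least one of }z_+,z_-.
\end{equation}

Let $Z=\hat h/(he^Y)$, stopped at $\zeta$ or when $\widehat\bB$ first arrives at a high vertex. By It\^o's formula, $\wrt Z=Z(\hat\theta-\theta-a)\cdot\wrt\widetilde\bB$ along the edges. At a vertex, $Z$ is multiplied by $\hat\pi_u/\pi_u$. So $Z$ is a nonnegative supermartingale starting at $1$, and so is $\exp(\widehat\Lambda-\Lambda-Y)$, which is $Z$ without its jumps.

Let $F$ be an event for the spine and $\Xi_s$ its conditional probability. Then $h\Xi$, like $h$, is a Wiener martingale along the edges and is additive at the vertices. The same computation shows that $Z\widehat\Xi$ is a supermartingale. Thus, for every stopping time $\tau$,
\begin{equation}\label{eq:transfer}
\E_\Q\big[Z_\tau;\ \text{the perturbed spine has realised $F$ by time }\tau\big]\leq\Q(F).
\end{equation}

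\smallskip\noindent\emph{The typical event.}
Let $\Omega$ be the event that, up to $\zeta$ and for both values of $z$,
\[
\Big|\int\theta\cdot\wrt\widetilde\bB\Big|\leq\sqrt{mD},\qquad\Big|\int\mathbf e\cdot\wrt\widetilde\bB\Big|\leq1,\qquad\widehat\Lambda\leq\Lambda+Y+D .
\]
By the exponential martingale inequality, $\Q(\Omega^c)\leq Ce^{-D/12}$. Put $G=(A_j\cap\Omega)\setminus(E_j\cup F_j\cup L_j)$.

On $G$ we have $\zeta=\sigma_{j+2m}$, because $\int|\theta|^2=6m$ would force $\Lambda>j+2m$. In each of the two phases, $\int|\theta|^2=2m+O(\sqrt{mD})$. Moreover $3z^2m\leq3$, $\int|a|^2=O(1)$ and $|\int\mathbf e\cdot\theta|\leq\sqrt6$. Therefore
\[
Y_s=z\int_{\sigma_j}^s\chi|\theta|^2+O\big(1+|z|\sqrt{mD}\big).
\]
On $G$ this gives
\[
\begin{array}{llll}
z=z_+:&\sup Y\leq D/50+O(1),&Y_{\sigma_{j+m}}=D/50+O(1),&Y_\zeta=O(1),\\[2pt]
z=z_-:&\sup Y=O(\sqrt D),&&Y_\zeta=-2D+O(\sqrt D).
\end{array}
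\]
Also $h\leq e^{1-0.99D}$ by \eqref{eq:ladder}. So in both cases $he^Y\leq e^{-0.96D}$ and $\widehat\Lambda<j+3m$ up to time $\zeta$.

\smallskip\noindent\emph{Three cases.}
Suppose first that $G$ occurs and, for one of the two values of $z$, the perturbed path meets a high vertex before $\zeta$. At that moment $Z\geq\eta e^{0.96D}\geq\eta^{1/20}/C$, and the perturbed spine realises $E_j$. By \eqref{eq:transfer}, this case has probability at most $C\eta^{-1/20}\Q(E_j)$.

On the rest of $G$, \eqref{eq:dich} gives $Z_\zeta\geq e^{-Y_\zeta}/4$ for at least one value of $z$. If this value is $z_-$, then $Z_\zeta\geq e^D$, which has probability at most $e^{-D}$.

If it is $z_+$, then $Z_\zeta\geq c$ for an absolute $c>0$. The event $A_j$ is determined at time $\sigma_{j+m}$, so the supermartingale property gives
\[
\Q\big(A_j,\ Z_{\sigma_{j+m}}<c/2,\ Z_\zeta\geq c\big)\leq\tfrac12\Q(A_j).
\]
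When $Z_{\sigma_{j+m}}\geq c/2$ instead, at time $\sigma_{j+m}$ we have $\hat h=Zhe^Y\geq e^{-0.98D}/C\geq e^{1-0.99D}$. By \eqref{eq:ladder}, the perturbed spine has then realised $F_j$. By \eqref{eq:transfer}, this has probability at most $2\Q(F_j)/c$. Adding these bounds and absorbing $\frac12\Q(A_j)$, we obtain \eqref{eq:window}.\qed

\section{Level crossings of the branching chain}\label{s:cross}
Let $f$ and $g$ be as in \eqref{eq:super}, and fix $2<q<\varrho$. Let $X_o$ have law $\gamma$ and be independent of the $W_v$. Define
\[
X_v=e^{-|v|\Bs}X_{v^-}+|v|^{-1/2}\big(I-e^{-2|v|\Bs}\big)^{1/2}W_v .
\]
Along each branch this is a stationary reversible chain with transition operators $P_{|v|}$. For a number $c\in[16,32]$, to be chosen, set
\[
s_v=\sup v+c|v|,\qquad\Gamma_v=g(s_v,X_v).
\]
If $w\subsetneq v$, then $8|v|\leq s_v-s_w\leq33|v|$.

Given $\psi$, let $\omega_v(\psi)$ be the supremum of
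\[
|\psi(X_{v_i})-\psi(X_v)|,\qquad|T(r)\psi(X_w)-\psi(X_v)|,\qquad|P_r\psi(X_w)-\psi(X_v)|
\]
over the children $v_i$, all $w\subseteq v$ and all $r\in[|v|,35|v|]$. Write $\omega_v=\omega_v(g(s_v))$. Since $T(s_{u^-}-s_u)g(s_u)\leq g(s_{u^-})$, the upward steps of $\Gamma$ satisfy
\begin{equation}\label{eq:step}
\Gamma_u-\Gamma_{u^-}\leq\omega_u+\omega_{u^-}.
\end{equation}

Let $\phi$ solve $-\phi'+\oA\phi=(\oA+\oL)g$ on $[0,34]$, with $\phi(34)=0$. We have $\|\oA^{-1/2}(\oA+\oL)g\|_2^2\leq C\cE(g)$. Testing the equation with $\phi$ and using \eqref{eq:super}, we get
\begin{equation}\label{eq:phi}
\int_0^{34}\Big(\cE(\phi)+\|\oA^{-1/2}\phi'\|_2^2\Big)\wrt r\leq C\|f\|_1 .
\end{equation}
Since $\partial_tg+\oL g\geq0$, the function $r\mapsto P_{r-s}(g-\phi)(r)$ is nondecreasing. That is,
\begin{equation}\label{eq:compare}
g(s)-P_{s'-s}g(s')\leq\phi(s)-P_{s'-s}\phi(s')\qquad(s\leq s').
\end{equation}
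Finally, put $\alpha_v=\big\||v|\oA P_{|v|}\phi(s_v)\big\|_2$.

\begin{lemma}\label{l:osc}
The number $c$ can be chosen so that $\sum_v(\E\omega_v^q+\alpha_v^2)\leq C\|f\|_1$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:mehler}, $\|\chi(X_u)-\chi(X_{u^-})\|_q\leq C|u|^{1/2}\|\nB\chi\|_q$. As $q>2$, summing over the depths gives
\[
\Big\|\max_{w\subseteq v}|\chi(X_w)-\chi(X_v)|\Big\|_q\leq C\sum_d2^{d/q}(2^{-d}|v|)^{1/2}\|\nB\chi\|_q\leq C|v|^{1/2}\|\nB\chi\|_q .
\]
Write $T(r)\psi=T(|v|)\psi-\int_{|v|}^r\oL T(r')\psi\wrt r'$, and similarly for $P$. Apply the last bound to each term, together with Lemma~\ref{l:mehler}(i). The outcome is
\[
\|\omega_v(\psi)\|_q\leq C\min\{\|\psi\|_q,\ |v|^{1/2}\|\nB\psi\|_q\}.
\]
Let $0\leq\psi\leq1$ and $\psi_j=(P_{2^{-j-1}}-P_{3\cdot2^{-j-1}})\psi$ for $j\in\mathbb Z$. Up to a constant, $\psi=\sum_jP_{2^{-j-1}}\psi_j$. Hence, for $|v|=2^{-k}$,
\[
2^{k/q}\|\omega_v(\psi)\|_q\leq C\sum_j\min\{1,2^{(j-k)/2}\}\,2^{(k-j)/q}\cdot2^{j/q}\|\psi_j\|_q .
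\]
The kernel is summable in $j-k$, and $\|\psi_j\|_q^q\leq\|\psi_j\|_2^2$ because $|\psi_j|\leq1$. By Young's inequality and the spectral theorem, with one vertex $v^k$ of each length $2^{-k}$,
\[
\sum_k2^k\|\omega_{v^k}(\psi)\|_q^q\leq C\sum_j2^j\|\psi_j\|_2^2\leq C\cE(\psi).
\]
Likewise $\sum_k2^k\|2^{-k}\oA P_{2^{-k}}\psi\|_2^2\leq C\cE(\psi)$ for any $\psi$. If $c$ is uniformly distributed, the laws of the $s_v$ with $|v|=2^{-k}$ add up to at most $2^k\wrt s$. So by \eqref{eq:super} and \eqref{eq:phi} the inequality holds on average over $c$.
\end{proof}

Fix such a $c$, and let $0<\delta\leq1$. For $b\in\delta\mathbb Z$, let $\cC(b)$ be the largest number of pairwise disjoint paths which start at a vertex with $\Gamma\leq b$ and end at a vertex with $\Gamma>b+\delta$.

\begin{proposition}\label{p:cross}
In the branching model, $\sum_{b\in\delta\mathbb Z}\E\,\cC(b)\leq C\delta^{-q}\|f\|_1$.
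\end{proposition}

\subsection*{Reduction to a flow}
Call the intervals $(b,b+\delta]$, $b\in\delta\mathbb Z$, \emph{bands}. A vertex $v$ is a \emph{top} if $\Gamma_v$ lies in the lower half of its band and $\Gamma_{v^-}$ lies in another band. A vertex $w\subsetneq v$ is an \emph{exit} of the top $v$ if $\Gamma$ stays in that band on the path from $v$ to $w^-$ and $\Gamma_w$ is above the band. In that case $\Gamma_w-\Gamma_v>\delta/2$. The exit is \emph{good} if
\begin{equation}\label{eq:good}
P_{|w|}\big(g(s_w)-P_{s_v-s_w}g(s_v)\big)(X_w)\geq\delta/4 .
\end{equation}
This holds whenever $\omega_v,\omega_w\leq\delta/8$. Let $\fm_v$ be the probability that $v$ is a top with a good exit, and let $\fm=\sum_v\fm_v$.

A path counted by $\cC(b)$ contains either a top with an exit in the band of $b$, or an upward step larger than $\delta/2$ which crosses $b$. A step of size $t$ crosses at most $1+t/\delta$ levels, and each vertex is an exit of at most one top. So by \eqref{eq:step} and Lemma~\ref{l:osc},
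\[
\sum_b\E\,\cC(b)\leq\fm+C\delta^{-q}\|f\|_1 .
\]
It remains to prove that $\fm\leq C\delta^{-2}\|f\|_1$.

Let $y_w^v$ be the probability, given $\cF_w$, that $v$ is a top and $w$ is its leftmost good exit. Put $Z^v=\sum_wy_w^v$, so that $\E Z^v=\fm_v$. If $w'$ lies to the right of $w$, this event is independent of $\cF_{w'}$ given $\cF_w$. Hence $\E y_w^vy_{w'}^v$ is the integral of $y_{w'}^v$ over the event, and the same is true for $w'=w$. The events are disjoint for different $w$, and $y_w^vy_{w'}^v=0$ if $w,w'$ are distinct and nested. Therefore
\begin{equation}\label{eq:second}
\E(Z^v)^2\leq2\fm_v .
\end{equation}
For $u\subsetneq v$ define
\[
h_u^v=\sum_{w\subseteq u}\E[y_w^v|\cF_u],\qquad\Delta_u^v=h_u^v-\bar h_u^v,\qquad h_u=\sum_vh_u^v,\qquad\Delta_u=\sum_v\Delta_u^v .
\]
In the last two sums only one $v$ can contribute, and it is determined by $\cF_{u^-}$. In particular $0\leq h_u\leq1$. For fixed $v$, the $\Delta_u^v$ are orthogonal and add up to $Z^v-\E[Z^v|\cF_v]$. Thus $\sum_u\|\Delta_u\|_2^2\leq2\fm$.

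We now pass to nonnegative functions on $\R^n$:
\[
\mu_u=\E[h_u|X_u=\cdot\,],\qquad\kappa_w^v=P_{|w|}\E[y_w^v|X_w=\cdot\,],\qquad\kappa_u=\sum_{w\subseteq u\subsetneq v}\kappa_w^v,\qquad\kappa^v=\sum_w\kappa_w^v .
\]
We measure them with the positive quadratic forms $\cQ_u(\psi)=\sk\psi{(P_{6|u|}-P_{12|u|})\psi}$.

\begin{lemma}\label{l:flow}
\begin{itemize}
\item[(i)] $P_{3|u|}\kappa_u=P_{4|u|}\mu_u+\varepsilon_u$ with $\sum_u\|\varepsilon_u\|_2^2\leq C\fm$. Also $\|P_{3|v|}\kappa^v\|_2^2\leq C\fm_v$.
\item[(ii)] $\sum_u\cQ_u(\kappa_u)\leq C\fm$.
\item[(iii)] Let $\cQ_{J,d}$ be the supremum of $\cQ_J(\sum_uc_u\kappa_u)$ over $c_u\in[0,1]$, where $u$ runs over the vertices at depth $d$ in the vertex $J$. Then $\sum_J\cQ_{J,d}\leq C(d+1)2^d\fm$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Fix a vertex $J$ and a real $\chi$ with $\|\chi\|_2\leq1$, and let $\psi=P_{3|J|}\chi$. The process $P_{|u|}\psi(X_u)$ is a martingale along each branch. Denote its increments by $\xi_u$, and put $\Delta_u'=\sum_{v\supsetneq J}\Delta_u^v$. Then
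\[
\sk{\varepsilon_J}\chi=\sk{\kappa_J}\psi-\E\big[h_JP_{|J|}\psi(X_J)\big]=\sum_{u\subsetneq J}\E[\Delta_u'\xi_u].
\]
Let $u$ be at depth $d$ in $J$. The time elapsed between $J$ and $u$ is less than $|J|$, so the three inequalities of Lemma~\ref{l:mehler}(iii) give
\[
\E[\xi_u^4|\cF_J]\leq C|u|^2\big(P_{3|J|}(|\nB P_{|J|}\chi|^2)(X_J)\big)^2 .
\]
Taking the maximum over depth $d$,
\[
\E\max_u\xi_u^2\leq\E\Big(\sum_u\E[\xi_u^4|\cF_J]\Big)^{1/2}\leq C2^{-d/2}|J|\,\cE(P_{|J|}\chi)\leq C2^{-d/2}.
\]
Hence $\|\varepsilon_J\|_2\leq C\sum_{d\geq1}2^{-d/4}\big\|\sum_u|\Delta_u'|\big\|_2$, with the inner sum at depth $d$.

For distinct $u,u'$ at depth $d$, conditional independence gives
\[
\E|\Delta_u'\Delta_{u'}'|\leq4\sum_{v\supsetneq J}\ \sum_{w\subseteq u,\,w'\subseteq u'}\E y_w^vy_{w'}^v .
\]
For given $d$, a pair $(w,w')$ appears for at most $d$ vertices $J$. So $\sum_J\big\|\sum_u|\Delta_u'|\big\|_2^2\leq(2+8d)\fm$ by \eqref{eq:second}, and the first claim follows. For the second, repeat the argument with $J=v$, with $\Delta_u^v$ in place of $\Delta_u'$ and with $\E[Z^v|\cF_v]$ in place of $h_J$. This time \eqref{eq:second} bounds all the norms by $C\fm_v^{1/2}$.

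(ii) Let $\mu_u^-=\E[\bar h_u|X_{u^-}=\cdot\,]$ and $d_u^2=\|\mu_u^-\|_2^2-\|P_{|u|}\mu_u^-\|_2^2$. By reversibility,
\[
\mu_u=P_{|u|}\mu_u^-+\E[\Delta_u|X_u=\cdot\,].
\]
With $\psi=P_{|u|}\mu_u^-$, the inner product of these two terms is $\E[\Delta_u(\psi(X_u)-P_{|u|}\psi(X_{u^-}))]$, which is at most $d_u\|\Delta_u\|_2$. Thus
\[
\|\mu_u\|_2^2\leq\|\mu_u^-\|_2^2-\tfrac12d_u^2+3\|\Delta_u\|_2^2 .
\]
Next, $\bar h_{u_0}+\bar h_{u_1}\leq h_u+\E[Z^u|\cF_u]$, and both terms on the right lie in $[0,1]$. So $\|\mu_{u_0}^-\|_2^2+\|\mu_{u_1}^-\|_2^2\leq\|\mu_u\|_2^2+3\fm_u$. Summing over the tree, with $\mu_o=0$, gives $\sum d_u^2\leq C\fm$. By the spectral theorem, $\cQ_u(\kappa_u)^{1/2}\leq Cd_u+\|\Delta_u\|_2+\|\varepsilon_u\|_2$.

(iii) Let $\Sigma_J=\sum_u\kappa_u$, summed at depth $d$ in $J$. The $\kappa_u$ are nonnegative and $P$ preserves positivity. Expanding the quadratic form, we therefore get
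\[
\cQ_{J,d}\leq\sum_u\cQ_J(\kappa_u)+\sum_{u\neq u'}\sk{\kappa_u}{P_{6|J|}\kappa_{u'}}=\|P_{3|J|}\Sigma_J\|_2^2-\sum_u\|P_{6|J|}\kappa_u\|_2^2 .
\]
By the spectral theorem, $\|P_{6|J|}\kappa_u\|_2^2\geq\|P_{3|u|}\kappa_u\|_2^2-2^{d+1}\cQ_u(\kappa_u)$.

Let $\Theta_J=P_{3|J|}\sum_v\kappa^v$, summed over the $v$ at depth less than $d$ in $J$. Then $P_{3|J|}\Sigma_J\leq P_{3|J|}\kappa_J+\Theta_J$. By (i), $P_{3|J|}\kappa_J\leq1+|\varepsilon_J|$, and so
\[
\|P_{3|J|}\Sigma_J\|_2^2\leq\|P_{3|J|}\kappa_J\|_2^2+2\|\Theta_J\|_1+\|\varepsilon_J\|_2^2+2\|\Theta_J\|_2^2 .
\]
Here $\sum_J\|\Theta_J\|_1\leq d\fm$, and $\sum_J\|\Theta_J\|_2^2\leq Cd2^d\fm$ by (i). Put $S_k=\sum_{|J|=2^{-k}}\|P_{3|J|}\kappa_J\|_2^2$. By (i), $S_k\leq C\fm$ for every $k$. Using (ii), we conclude that
\[
\sum_J\cQ_{J,d}\leq\sum_{k\leq N-d}(S_k-S_{k+d})+C(d+1)2^d\fm\leq C(d+1)2^d\fm .\qedhere
\]
\end{proof}

\subsection*{End of the proof of Proposition~\ref{p:cross}}
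By \eqref{eq:good} and \eqref{eq:compare},
\[
\frac\delta4\,\fm\leq\sum_{v,w}\big\langle\kappa_w^v,\ \phi(s_w)-P_{s_v-s_w}\phi(s_v)\big\rangle .
\]
Let $\Pi_u$ be the spectral projection of $\oA$ for $[0,1/|u|]$, and let $I_u=[s_u,s_{u^-}]$. The second argument of the inner product equals
\[
(I-\Pi_w)\phi(s_w)+(\Pi_v-P_{s_v-s_w})\phi(s_v)+\sum_{w\subseteq u\subsetneq v}(\Pi_u-\Pi_{u^-})\phi(s_{u^-})-\sum_{w\subseteq u\subsetneq v}\int_{I_u}\Pi_u\phi'\wrt r .
\]
We show that each of the four terms contributes at most $C(\fm\|f\|_1)^{1/2}$. This gives $\fm\leq C\delta^{-2}\|f\|_1$.

For the first term, $\sum_v\kappa_w^v=P_{|w|}\nu_w$ with $0\leq\nu_w\leq1$ and $\sum_w\|\nu_w\|_1=\fm$. The contribution is at most $C\sum_w\|\nu_w\|_2\,\alpha_w$.

For the second, write $P_{s_v-s_w}=P_{8|v|}-\int_{8|v|}^{s_v-s_w}\oA P_r\wrt r$. Any partial sum of the $\kappa_w^v$ lies between $0$ and $\kappa^v$. So the contribution is at most $C\sum_v\|P_{3|v|}\kappa^v\|_2\,\alpha_v$.

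The third contributes at most $C\sum_u\cQ_u(\kappa_u)^{1/2}\alpha_{u^-}$. In these three cases Lemmas~\ref{l:osc} and~\ref{l:flow} give the desired bound.

For the fourth, by \eqref{eq:phi} it suffices to show that
\begin{equation}\label{eq:last}
\int\cE\Big(\sum_u\one_{I_u}(r)\Pi_u\kappa_u\Big)\wrt r\leq C\fm .
\end{equation}
Expand the square, and group the pairs $(u,u')$ with $|u'|=2^{-d}|u|$. If $I_{u'}$ meets $I_u$, then $u'$ lies in one of boundedly many vertices $J$ with $|J|=|u|$ near $u$. Moreover $|I_u\cap I_{u'}|\leq33\cdot2^{-d}|u|$, $\Pi_u\Pi_{u'}=\Pi_u$ and $|u|\,\cE(\Pi_u\psi)\leq C\cQ_u(\psi)$. So the left-hand side of \eqref{eq:last} is at most
\[
C\sum_{d\geq0}2^{-d}\Big(\sum_u\cQ_u(\kappa_u)\Big)^{1/2}\Big(\sum_J\cQ_{J,d}\Big)^{1/2}\leq C\fm\sum_{d\geq0}(d+1)^{1/2}2^{-d/2}.\qed
\]

\section{Proof of Theorem~\ref{t:finite}}\label{s:proof}
We keep the notation of Section~\ref{s:cross}. Fix $a\in\{\delta,2\delta,\dots\}$ with $a+5\delta<1$. Define $\beta_v$ by means of the events $\{\Gamma_\ell>a+5\delta\}$, and $p_v$ by means of the events $\{\Gamma_\ell>a+4\delta\}$.

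\begin{lemma}\label{l:K}
If $\inf v>0$, then $\beta_v\leq Kp_v$, where $K=C\log(2/\delta)\geq1$.
\end{lemma}
\begin{proof}
Suppose first that $|v|\leq c_0\delta\inf v$ for a small $c_0$. Condition on $\cF_v$, and rescale the vectors below $v$ by $|v|^{-1/2}$. Changing the rescaled vectors by $\xi$ moves $X_\ell$ by $\Bs^{1/2}\xi'$, where $\xi'$ is linear in $\xi$ and $|\xi'|\leq(2|v|)^{1/2}\sum|\xi_k|$. By Lemma~\ref{l:mehler}(ii), the functions
\[
\Psi_\ell=\frac R\delta\Big(\log T(s_\ell)f(X_\ell)-\log\log\frac1{1-a-4\delta}\Big)
\]
satisfy \eqref{eq:semi}. Now $\Psi_\ell>0$ means $\Gamma_\ell>a+4\delta$. Also $\Gamma_\ell>a+5\delta$ implies $\Psi_\ell>R$, because $y\mapsto1-\exp(-e^y)$ is $1$-Lipschitz. So Theorem~\ref{t:cover} gives $\beta_v\leq Cp_v$.

In general $\inf v\geq|v|$, so after $C\log(2/\delta)$ generations we reach such vertices, or leaves. Each generation increases the constant by at most $1$. Indeed, suppose $\beta\leq K'p$ at both children, with $K'\geq1$, and let $y=\min\{\bar p_{v_0}+\bar p_{v_1},1/K'\}$. Then $\beta_v\leq K'y$ and $p_v\geq y-y^2/4\geq y\,(1-1/(4K'))$.
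\end{proof}

\subsection*{Tokens}
Call $v$ \emph{low} if $\Gamma_v\leq a+3\delta$. Call it \emph{marked} if it is low and contains a leaf with $\Gamma_\ell>a+4\delta$. Let $\cN$ be the largest number of disjoint marked vertices, so that $\cN\leq\cC(a+3\delta)$.

Let $m_v$ be the probability, given $\cF_v$, that $v$ contains a marked vertex, and let $o_v=\bar m_{v_0}\bar m_{v_1}$. Then
\[
m_v\geq\bar m_{v_0}+\bar m_{v_1}-o_v,
\]
with equality if $v$ is not low, while $m_v=p_v$ if $v$ is low. At most $\cN$ vertices have marked vertices in both children, so $\E\sum_vo_v\leq\E\cN$.

We now declare each vertex \emph{idle}, \emph{armed}, or \emph{carrying a token}, in an adapted way.
\begin{itemize}
\item The vertices with $\inf v=0$ carry one token, which is not counted. Their right children start idle.
\item The children of an idle or armed vertex start in the state of their parent.
\item A counted token passes to the child with the larger $\bar m$, the left one in case of a tie. The other child starts idle.
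\item An idle vertex which is low becomes armed, and is called an \emph{arming vertex}. After this, an armed vertex with $\beta_v=1$ receives a new token.
\end{itemize}
Let $n$ be the number of counted tokens.

\begin{lemma}\label{l:tokens}
$\E n\leq12K^2\,\E\cN$.
\end{lemma}
\begin{proof}
An arming vertex $v$ generates on average $\beta_v\leq Kp_v=Km_v$ tokens before its armed region ends. Let $\Sigma$ be the expected sum of $\bar m_u$ over the idle-starting children of vertices with a token. At a vertex which remains idle, $\bar m_{v_0}+\bar m_{v_1}=m_v+o_v$. Consequently
\[
\E n\leq K(\Sigma+\E\cN).
\]
The right children of the vertices with $\inf v=0$ are disjoint, so they contribute at most $\E\cN$ to $\Sigma$.

Let $\epsilon=1/(4K)$ and $\chi(m)=\min\{m,2\epsilon\}$. If a counted token passes from $v$ to $u$, and $u'$ is the other child, then
\[
\bar m_{u'}\leq\chi(m_v)-\chi(\bar m_u)+o_v/\epsilon .
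\]
For $\bar m_u\geq\epsilon$ this follows from $m_v\geq\bar m_u$. For $\bar m_u<\epsilon$ it follows from $\chi(m_v)\geq\bar m_u+\bar m_{u'}-o_v$. By concavity, $\chi(\bar m_u)\geq\E[\chi(m_u)|\cF_v]$. Telescoping along each token, we get
\[
\Sigma\leq\E\cN+2\epsilon\,\E n+\E\cN/\epsilon ,
\]
and the lemma follows.
\end{proof}

\subsection*{Passage to the common model}
Let $\mathcal P_a$ be the largest number, in the common model, of disjoint paths from a vertex with $\Gamma\leq a+\delta$ to a leaf with $\Gamma>a+5\delta$. Take such a path, and let $w$ be its last low vertex.

Suppose that no counted token is created on the path. The vertex $w$ is not idle, as it is low. It is not armed either, since $\beta=1$ at the final leaf. So a single token travels along the path from its start to $w$. If $\Gamma_w>a+2\delta$, that token makes an upcrossing from $\Gamma\leq a+\delta$ to $\Gamma>a+2\delta$. Otherwise the step after $w$ goes from $\Gamma\leq a+2\delta$ to $\Gamma>a+3\delta$.

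Thus $\mathcal P_a$ is at most the sum of three counts: $n$, the number of such upcrossings completed along the trajectories of the tokens, and the number of such steps. Each count is a sum of adapted indicators, so by \eqref{eq:same} we may take its expectation in the branching model. There the last two are at most $\cC(a+\delta)$ and $2\cC(a+2\delta)$. Lemma~\ref{l:tokens} and Proposition~\ref{p:cross} yield
\begin{equation}\label{eq:static}
\sum_a\E\,\mathcal P_a\leq C\delta^{-q}\log^2(2/\delta)\,\|f\|_1 .
\end{equation}

\subsection*{Crossings of an orbit}
Let $D_a(x)$ be the supremum of the $k$ for which there are times $t_1<t_1'<\dots<t_k<t_k'\leq1$ with $g(t_i,x)>a+5\delta$ and $g(t_i',x)<a$. Let $D_a^N(x)$ be the same count under the restrictions $t_i=s_{\ell_i}$ for some leaves $\ell_i$, and $t_i'\geq t_i+2^{-N}$. By continuity, $D_a\leq\liminf_ND_a^N$.

In the common model all $X_\ell$ equal one point $x$ of law $\gamma$. Given times as in the definition of $D_a^N(x)$, let $v^i$ be the largest vertex containing $\ell_i$ with $s_{v^i}+|v^i|\leq t_i'$. It is not the root, so $r=t_i'-s_{v^i}\in[|v^i|,35|v^i|]$. For $j>i$ we have $s_{\ell_j}>t_i'>s_{v^i}$, so $\ell_j\not\subseteq v^i$. Hence the paths from $v^i$ to $\ell_i$ are pairwise disjoint. By \eqref{eq:super},
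\[
a>g(t_i',x)\geq T(r)g(s_{v^i})(x)\geq\Gamma_{v^i}-\omega_{v^i}.
\]
So either the $i$th path is of the kind counted by $\mathcal P_a$, or $\Gamma_{v^i}-\omega_{v^i}<a<\Gamma_{v^i}-\delta$. For a given vertex, the second alternative holds for at most $(\omega/\delta)^q$ values of $a$. Furthermore, $\E\omega_v^q$ is no larger in the common model than in the branching one: in the definition of $\omega_v$, all $w$ and all children may then be taken on a single branch. By \eqref{eq:static}, Lemma~\ref{l:osc} and Fatou's lemma,
\[
\sum_a\int D_a\wrt\gamma\leq C\delta^{-q}\log^2(2/\delta)\,\|f\|_1 .
\]

The number of upcrossings of $[a,a+5\delta]$ is at most $D_a+\one_{\{g(1,\cdot)\geq a\}}$, and $\sum_a\gamma\{g(1,\cdot)\geq a\}\leq\|f\|_1/\delta$. Any increment of $g(\cdot,x)$ of size in $(8\delta,16\delta]$ crosses one of these intervals. Taking $\delta=2^{-j}$ and summing, we find
\[
\int(\var_\varrho g)^\varrho\wrt\gamma\leq C\sum_{j\geq4}2^{-j\varrho}\,2^{jq}j^2\,\|f\|_1 .
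\]
Since $q<\varrho$, this is \eqref{eq:strong}, and Theorem~\ref{t:finite} is proved.\qed

\begin{corollary}
For $\varrho>2$, the operator $\cV_\varrho$ of the heat semigroup on $\R^n$ is of weak type $(1,1)$ for Lebesgue measure, with a constant depending only on $\varrho$.
\end{corollary}
\begin{proof}
Take $B=I$, $f\in C_c(\R^n)$ and $f_\epsilon=f(\cdot/\epsilon)$. As $\epsilon\to0$ we have $T(\epsilon^2t)f_\epsilon(\epsilon x)\to e^{t\Delta}f(x)$, and the density of $(2\pi)^{n/2}\epsilon^{-n}\wrt\gamma(\epsilon x)$ increases to $1$. Apply Theorem~\ref{t:finite} on finite sets of times, and use Fatou's lemma and density.
\end{proof}

\section{Infinite dimensional setting}
Let $(T(t))_{t>0}$ be an Ornstein-Uhlenbeck semigroup on a real separable Banach space, with invariant Gaussian measure $\gamma_\infty$, under the hypothesis (H$\gamma_\infty$) of \cite[Section~8]{CD}. Let $\mathcal H_\infty$ be the reproducing kernel Hilbert space of $\gamma_\infty$. We use three known facts, all recalled there.

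First, $T(t)$ is the second quantisation of a contraction semigroup $S_\infty^*(t)$ on $\mathcal H_\infty$ \cite{CG,GvN}. Second, if $T$ is analytic on $L^2(\gamma_\infty)$, then it is contractive in a sector \cite[Theorem~8.1]{GvN}. Third, in that case the negative generator of $S_\infty^*$ is associated with a closed, densely defined bilinear form $\mathfrak b$. Its complexification has numerical range in the sector of half-angle $\vartheta_2^*<\pi/2$, the sectoriality angle of the negative generator $\oL$ of $T$ on $L^2(\gamma_\infty)$ \cite{MvN}.

The tensor power $T^{\otimes k}$ acts on $L^1(\gamma_\infty^{\otimes k})$. It is the Ornstein-Uhlenbeck semigroup built on $k$ copies of $S_\infty^*$, so it is analytic with the same angle whenever $T$ is analytic.

\section{Variation of infinite dimensional Ornstein-Uhlenbeck semigroups}
\begin{theorem}\label{t:infinite}
Let $2<\varrho<\infty$. The following are equivalent.
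\begin{itemize}
\item[(i)] $T$ is analytic on $L^2(\gamma_\infty)$.
\item[(ii)] The operators $\cV_\varrho$ of $T^{\otimes k}$, $k\geq1$, are of weak type $(1,1)$ with a common constant.
\end{itemize}
In this case the constant depends only on $\varrho$ and $\vartheta_2^*$. Moreover, for every $f\in L^1(\gamma_\infty)$ there is a version of $(T(t)f)_{t\geq0}$ whose orbits are almost all continuous on $[0,\infty)$ and of finite $\varrho$-variation. In particular, $T(t)f\to f$ almost everywhere as $t\to0$.
\end{theorem}
\begin{proof}
Assume (i). It is enough to prove \eqref{eq:main} for $T$ itself. Choose increasing finite dimensional subspaces $H_n$ whose union is dense in the domain of $\mathfrak b$, and let $\pi_n$ be the orthogonal projections onto them. Let $B_n$ be the operator of the form $\mathfrak b+n^{-1}\sk\cdot\cdot$ on $H_n$. It has positive definite symmetric part and angle at most $\vartheta_2^*$.

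By the convergence of the Galerkin method, $(I+B_n)^{-1}\pi_n$ tends strongly to the corresponding resolvent of $S_\infty^*$. By the Trotter-Kato theorem, $e^{-tB_n}\pi_n\to S_\infty^*(t)$ strongly. So the second quantisations converge strongly to $T(t)$ on $L^2(\gamma_\infty)$. Each of them is a conditional expectation followed by a semigroup to which Theorem~\ref{t:finite} applies. This gives \eqref{eq:main} for finite sets of times and $f\in L^2$. The general case follows by density and monotone convergence.

For $f$ in the $L^2$-domain of $\oL$, the formula $T(t)f=f-\int_0^tT(s)\oL f\wrt s$ provides continuous orbits. Approximate $f\in L^1$ rapidly by such functions. By \eqref{eq:main}, almost all of their orbits converge uniformly, and the last assertions follow.

Now assume (ii), with constant $C_0$. Let $f$ be a real bounded function of mean zero in the domain of $\oL$, and let $t>0$. Suppose that $\|f\|_2^2-\|T(t)f\|_2^2\leq1$, and put $d=\|f-T(t)f\|_2$. We test (ii) on the unimodular functions
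\[
F_k(x_1,\dots,x_k)=\exp\Big(\frac i{\sqrt k}\sum_{j=1}^kf(x_j)\Big).
\]
Taylor's formula gives, uniformly,
\[
\log T(s)e^{if/\sqrt k}=\frac i{\sqrt k}T(s)f-\frac1{2k}\Big(T(s)(f^2)-(T(s)f)^2\Big)+O(k^{-3/2}).
\]
Let $G$ be an isonormal Gaussian process on $L^2(\gamma_\infty)$. By the central limit theorem and the law of large numbers, the finite dimensional distributions of $(T^{\otimes k}(s)F_k)_{s>0}$ converge to those of
\[
Y_s=\exp\Big(iG(T(s)f)-\tfrac12\big(\|f\|_2^2-\|T(s)f\|_2^2\big)\Big).
\]
Hence $\mathbb P\{\var_\varrho Y>\alpha\}\leq C_0/\alpha$.

The phase $G(T(s)f)=G(f)-\int_0^sG(T(r)\oL f)\wrt r$ is continuous. With probability greater than $1/2$, it changes by at least $d/2$ between $0$ and $t$. Since $|Y_s|\geq e^{-1/2}$ on $[0,t]$, the process $Y$ then makes $\lfloor d/(2\pi)\rfloor$ successive increments of modulus greater than $1$. Therefore $d\leq K$ for some $K=K(C_0,\varrho)\geq1$.

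By homogeneity and density, and since constants are invariant,
\[
\|f-T(t)f\|_2^2\leq K^2\big(\|f\|_2^2-\|T(t)f\|_2^2\big),\qquad f\in L^2(\gamma_\infty),\ t>0 .
\]
If $\|f\|_2=1$ and $d=\|f-T(t)f\|_2\geq1$, then $\|T(t)f\|_2\geq d-1$, so $d^2\leq K^2d(2-d)$. It follows that
\[
\sup_{t>0}\|I-T(t)\|\leq\frac{2K^2}{1+K^2}<2 .
\]
By the theorem of Neuberger and Kato, a strongly continuous semigroup with $\limsup_{t\to0}\|I-T(t)\|<2$ is analytic \cite[Section~2.5]{Pa}. This proves (i).
\end{proof}

\end{document}
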